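# Compactness of Willmore surfaces beyond the $8\pi$ threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every genus $p\ge1$, the Willmore surfaces in $\mathbb R^3$ with energy at most $8\pi+\delta_p$ form a compact set modulo Möbius transformations. No assumption on the conformal class is made. For Willmore tori, we show that the conformal class is controlled by any energy bound below $16\pi$, which is sharp, and that embedded Willmore tori are compact under an arbitrary energy bound.

## 1 Introduction

Let $\Sigma$ be a closed, connected, oriented surface of genus $p$, and let $\Phi\colon\Sigma\to\mathbb R^3$ be a smooth immersion with induced metric $g$ and Gauss map $n$. We write $dn=-d\Phi\circ A$, $H=\frac12\operatorname{tr}A$ and $\mathring A=A-H\,\mathrm{id}$. The Willmore energy is
$$\mathcal W(\Phi)=\int_\Sigma H^2\,d\mu .$$
Its critical points, the *Willmore immersions*, are the solutions of $\Delta_gH+|\mathring A|^2H=0$. Both the energy and the equation are Möbius invariant. A set of immersions is *compact modulo Möbius transformations* if every sequence in it has a subsequence which, after composition with Möbius transformations and diffeomorphisms, converges smoothly to an immersion.

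Kuwert–Schätzle [8] proved this property for Willmore tori with $\mathcal W\le8\pi-\delta$. By Bernard–Rivière [1], together with the solution of the Willmore conjecture by Marques–Neves [15], it holds under the same bound in every genus. The number $8\pi$ enters through the conformal class. For arbitrary immersions, [7, 20] and [15] give
$$\liminf_{k\to\infty}\mathcal W(\Phi_k)\ge8\pi\quad\text{whenever the conformal classes of }\Phi_k\text{ diverge in the moduli space},\tag{1.1}$$
and this bound is optimal.

The known compactness theorems above $8\pi$ *assume* that the conformal classes stay in a compact subset of the moduli space. Under this assumption, a sequence of Willmore immersions of genus $p\ge1$ subconverges smoothly modulo Möbius transformations in each of the following cases:

- **(A)** $\limsup\mathcal W<12\pi$ (Laurain–Rivière [10, Theorem 0.2]);
- **(B)** $p=1$ and $\limsup\mathcal W\le12\pi$ (Marque [14, Theorem 1.6]);
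- **(C)** the surfaces are embedded and have bounded energy (Li [11, Theorem 1.4]).

Willmore surfaces with diverging conformal classes are studied in [10, 12, 16]. These works describe the degenerating collars, but they do not determine the energies at which closed Willmore surfaces can degenerate. The purpose of this article is to show that they cannot do so at $8\pi$, and to find the exact threshold for tori.

### 1.1 Compactness in every genus

**Theorem 1.1.** *For every $p\ge1$ there is $\delta_p>0$ such that the set of Willmore immersions of genus $p$ into $\mathbb R^3$ with $\mathcal W\le8\pi+\delta_p$ is compact modulo Möbius transformations.*

Our starting point is the work of Scharrer–Schlierf–West [21]. They order the bubbles of a degenerating sequence by their scales in space, follow descending paths of bubbles, and count ends. They conclude that at energy $8\pi$, every degenerating sequence of immersions is a double tree of planes joined by catenoids. We use their method and their classification, and we show that such a configuration cannot be critical.

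The obstruction comes from the conserved residue $R$ of a neck. Where two sheets lie over each other, the difference of their mean curvature spheres is approximately a multiple $\ell V$ of a vector $V$ determined by $R$. The factor $\ell$ is bounded at a catenoid and grows linearly along a neck. At a branching of the tree, the residues therefore point in the same direction and cannot cancel. So $\ell$ is unbounded at the root of the tree, which is impossible because the root can be chosen to be a catenoid as well.

An obstruction by sign is familiar from the compactness theorem of Choi–Schoen [3] for minimal surfaces. The role of the rotation residue in a single neck was found in [10, 12]. Martino [16] observed that the mean curvature spheres follow a geodesic there.

### 1.2 The sharp threshold for tori

**Theorem 1.2.** *For every $\Lambda<16\pi$, the conformal classes of the Willmore tori in $\mathbb R^3$ with $\mathcal W\le\Lambda$ lie in a compact subset of the moduli space. This is false for $\Lambda=16\pi$. Moreover, the set of Willmore tori with $\mathcal W\le12\pi$ is compact modulo Möbius transformations.*

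**Theorem 1.3.** *For every $\Lambda<\infty$, the set of embedded Willmore tori in $\mathbb R^3$ with $\mathcal W\le\Lambda$ is compact modulo Möbius transformations.*

Thus, for tori, the assumption on the conformal class can be dropped from (A), (B) and (C). Our proof gives no value for $\delta_p$, and we do not know whether (A) holds without that assumption for $p\ge2$. We also do not settle the question, discussed in [14], whether tori with bounded conformal class can bubble between $12\pi$ and $16\pi$.

### 1.3 Structure of the article

- Section 2 recalls the conformal Gauss map and the bubble graph.
- Section 3 studies two necks with opposite residues. Its main result is Proposition 3.7.
- Section 4 proves Theorem 1.1.
- Section 5 proves Theorems 1.2 and 1.3.
- The appendices contain two neck estimates and some facts about minimal spheres.

## 2 Residues and the bubble graph

We usually omit the index $k$ of a sequence, and we pass to subsequences freely. We write $\lesssim$, $\approx$ and $O(\cdot)$ for estimates whose constants are independent of $k$ and of the position on a neck.

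### 2.1 The conformal Gauss map

Write Minkowski space as $\mathbb R^{4,1}=\mathbb R\xi\oplus\mathbb R^3\oplus\mathbb R\eta$, where $\xi,\eta$ are null vectors orthogonal to $\mathbb R^3$ with $\langle\xi,\eta\rangle=-1$. The conformal Gauss map of $\Phi$ is
$$Y=H\xi+N+F\eta,\qquad N=n+H\Phi,\qquad F=\Phi\cdot n+\tfrac12H|\Phi|^2 .$$
It satisfies $\langle Y,Y\rangle=1$, $\langle dY,dY\rangle_g=|\mathring A|^2$ and
$$dN=dH\,\Phi-d\Phi\circ\mathring A,\qquad dF=\Phi\cdot dN-\tfrac12|\Phi|^2\,dH.\tag{2.1}$$
Möbius transformations act on $\pm Y$ by Lorentz transformations. By Bryant [2], $\Phi$ is Willmore if and only if
$$\Delta_gY+|\mathring A|^2Y=0.\tag{2.2}$$
In this case, the *residue* of a closed curve $\gamma$ with unit conormal $\nu$,
$$R(\gamma)=\frac1{2\pi}\int_\gamma Y\wedge\partial_\nu Y\,ds\in\Lambda^2\mathbb R^{4,1},$$
depends only on the homology class of $\gamma$. It does not depend on the sign of $n$.

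On a minimal surface, $n\times\partial_\nu n=\pm\partial_sn$, and an integration by parts gives
$$R(\gamma)=\pm\frac1{2\pi}\Big(\int_\gamma\nu\,ds\Big)\wedge\eta.\tag{2.3}$$
So the residue vanishes exactly when the flux does. In particular, the ends of a catenoid have nonzero residue.

A *frame* is a point $q$ of hyperbolic space $\mathbb H^4\subset\mathbb R^{4,1}$. It defines the Euclidean norm $|Z|_q^2=\langle Z,Z\rangle+2\langle Z,q\rangle^2$, and hence a norm on bivectors. In the upper half-space model, $q=(y,s)$ consists of a center and a scale, and $|Y|_q$ is the size of the conformal Gauss map of $(\Phi-y)/s$. For $q=(0,e^t)$ we write
$$|h\xi+z+f\eta|_t^2=e^{2t}h^2+|z|^2+e^{-2t}f^2 .$$
On both vectors and bivectors,
$$|\cdot|_q\le e^{\operatorname{dist}(q,q')}|\cdot|_{q'}.\tag{2.4}$$
Finally, we put $\iota_Z(U\wedge V)=\langle Z,U\rangle V-\langle Z,V\rangle U$.

### 2.2 The graph structure

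Let $\Phi_k$ be Willmore immersions of genus $p\ge1$ with bounded energy and diverging conformal classes. We use the bubble graph of [21, Section 2 and Lemma 3.1], which builds on [1, 9, 10]. The convergence is smooth by $\varepsilon$-regularity [19]. After passing to a subsequence, $\Sigma$ decomposes into bubble domains and long cylinders. These are the vertices and edges of a finite, connected, oriented graph with the following properties.

**(G1)** A vertex $v$ carries a closed Riemann surface with one puncture for each adjacent edge, a frame $(y^v_k,s^v_k)$, and a branched conformal immersion $\Psi^v$ with $\int|A|^2<\infty$, called a *bubble*. In suitable charts, $(\Phi_k-y^v_k)/s^v_k\to\Psi^v$ smoothly away from the punctures. All ends and branch points of $\Psi^v$ are punctures, and $\sum_v\mathcal W(\Psi^v)\le\liminf\mathcal W(\Phi_k)$.

**(G2)** An edge from $u$ to $v$ has a multiplicity $m\ge1$. At the corresponding punctures $z^u$ and $z^v$, the bubble $\Psi^u$ has a finite point of multiplicity $m$, and $\Psi^v$ has an end of multiplicity $m$. Moreover, $s^v/s^u\to0$ and $(y^v-y^u)/s^u\to\Psi^u(z^u)$.

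**(G3)** Far from the two ends of a cylinder, every rescaled limit is the cover $z\mapsto z^m$ of a plane. Every flat bubble has at least three edges.

**(G4)** If $p=1$, all bubbles are spheres, and the graph is a cycle with trees attached. The cylinders of the cycle are straight subcylinders of the flat torus, homotopic to its shortest closed geodesic.

We need (G3) only for tori and in Proposition 2.1 below, where it is automatic. For tori, it is arranged as in [10]. Each non-flat limit on a cylinder is added as a vertex. This process stops because such a limit has $\int|A|^2\ge8\pi$, by the description in Lemma 5.1. A flat vertex with two edges is of the form $z^m$ and is merged with its cylinders. Afterwards, every non-flat limit of rescalings is a bubble.

If we compose $\Phi_k$ with Möbius transformations, the graph has to be computed anew. The limit on the domain of $v$ is then replaced by a Möbius image of $\Psi^v$, and suitable inversions make this image compact [21, Section 3.2].

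**Proposition 2.1** ([21, Theorem 1.3, Lemma 4.1, and Type 1 in Proposition 5.1 and Corollary 5.2]). *Suppose in addition that $\mathcal W(\Phi_k)\to8\pi$. After suitable Möbius transformations, the graph consists of two copies of a rooted tree $\mathcal T$, glued along the root and the leaves. The edges point away from the root and have multiplicity one.*

*The root has one child. Its bubble is a compact inverted catenoid, punctured at the two preimages of its double point. The bubbles at the $p$ leaves are catenoids. All other bubbles are planes, and the two copies of such a vertex have the same frame. The bubbles exhaust $\lim\int|A_k|^2\,d\mu_k$.*

## 3 Pairs of necks

### 3.1 A single neck

**Definition 3.1.** A *neck* is a sequence of conformal Willmore immersions $\Phi\colon[a,b]\times\mathbb S^1\to\mathbb R^3$ with $L=b-a\to\infty$ and the following property. For every sequence $t_k\in[a,b]$, the maps $e^{-t_k}\Phi(t_k+\cdot,\cdot)$ subconverge smoothly to an immersion into $\mathbb R^3\setminus\{0\}$. If $t_k-a\to\infty$ and $b-t_k\to\infty$, the limit is $e^t(\cos\theta,\sin\theta,0)$, up to an orthogonal map and a dilation.

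**Lemma 3.2.** *Consider an edge of multiplicity one from $u$ to $v$. After removing pieces of bounded length from its cylinder, $\Phi-y^v$ is a neck with $a=\log s^v+O(1)$ and $b=\log s^u+O(1)$.*

The proof is given in Appendix A.

On a neck, $|\Phi|\approx e^t$ and $|Y|_t\lesssim1$. Let $\nabla$ and $\Delta$ refer to the flat cylinder, and put
$$M(t)=\max_\theta|\nabla N(t,\theta)|.$$
By Definition 3.1, for each $\varepsilon>0$ there is $T$ such that, for large $k$,
$$\frac{|\Phi\cdot n|}{|\Phi|}+|\Phi||H|+M\le\varepsilon\quad\text{on }[a+T,b-T]\times\mathbb S^1.\tag{3.1}$$
We always shorten a neck so that (3.1) holds on all of $[a,b]$ with a small absolute constant $\varepsilon_0$.

Pair the first identity in (2.1) with tangent vectors. Since $\mathring A$ is symmetric and trace-free, the trace and the antisymmetric part of the result give $|\Phi||\nabla H|\le C|\nabla N|$. Hence also $|\nabla\Phi||\mathring A|\le C|\nabla N|$. With (2.1) and (2.2), we obtain
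$$|\nabla Y|_t\approx|\nabla N|,\qquad|\Delta N|\le C|\nabla N|^2,\qquad|n\cdot\nabla N|\le C\varepsilon_0|\nabla N|,\tag{3.2}$$
where $C$ is an absolute constant.

A bar denotes the mean over $\{t\}\times\mathbb S^1$. The residue of the neck is $R=\overline{Y\wedge\partial_tY}$. Two of its components are
$$\tau=\overline{N\wedge\partial_tN},\qquad\sigma=\overline{H\partial_tF-F\partial_tH}.$$
They do not depend on $t$, and $|\tau|\le|R|_t\lesssim M(t)$. Split $Y$ into its mean and the remainder, and use $\langle Y,Y\rangle=1$. With errors measured in $|\cdot|_t$, this gives
$$R=\bar Y\wedge\bar Y'+O(M^2),\qquad\bar Y'=\iota_{\bar Y}R+O(M^2),\qquad\langle\bar Y,\bar Y\rangle=1+O(M^2).\tag{3.3}$$

**Lemma 3.3.** *Let $M_a$ and $M_b$ be the maxima of $M$ on $[a,a+1]$ and $[b-1,b]$. Then*
$$M(t)\lesssim|\tau|+e^{a-t}M_a+e^{t-b}M_b\quad\text{on }[a,b].$$

This is a version of the standard decay estimate for harmonic maps on long cylinders, cf. [18]. We prove it in Appendix A. Together with (2.4), it shows that
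$$M_a\lesssim|R|_a\ \text{ and }\ M_b\lesssim|R|_b\quad\Longrightarrow\quad M(t)\lesssim|R|_t\ \text{ on }[a,b].\tag{3.4}$$

### 3.2 Opposite residues

A *pair of necks* consists of two necks $\Phi^+$ and $\Phi^-$ over the same interval, with residues $R$ and $-R$. For a pair, we write $M=M^++M^-$.

**Lemma 3.4.** *A pair of necks satisfies $|\tau|\lesssim Le^{-L/2}$. Consequently, for each $\varepsilon>0$ there are $T$ and unit vectors $n^\pm=n^\pm_k\in\mathbb R^3$ such that $|Y^\pm-n^\pm|_t\le\varepsilon$ on $[a+T,b-T]\times\mathbb S^1$ for large $k$.*

*Proof.* After a dilation, $[a,b]=[-L/2,L/2]$. Suppose that $Le^{-L/2}=o(|\tau|)$ along a subsequence, and consider one of the two necks. Lemma 3.3 gives $M(t)\lesssim|\tau|+e^{|t|-L/2}$. We integrate $|\partial_tF|\lesssim e^tM$ from $a$ and $|\partial_tH|\lesssim e^{-t}M$ from $b$. For every fixed $t$, this gives
$$\limsup_{k\to\infty}\frac{M(t)+e^t|H|+e^{-t}|F|}{|\tau|}\le C,$$
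with $C$ independent of $t$.

Also $|\tau|\lesssim M(0)\to0$. By (2.2), the functions $H/|\tau|$, $F/|\tau|$ and $(N-N(0,0))/|\tau|$ therefore subconverge in $C^1_{\rm loc}$ to harmonic functions on $\mathbb R\times\mathbb S^1$. Put $\omega=(\cos\theta,\sin\theta,0)$. After an orthogonal map and a dilation, which change neither $|\tau|$ nor $\sigma$, we have $\Phi\to e^t\omega$. The growth bounds force the three limits to be
$$e^{-t}\,\alpha\cdot\omega,\qquad e^t\,\beta\cdot\omega,\qquad t\kappa,$$
with $\alpha,\beta\in\mathbb R^2\times\{0\}$ and $\kappa\in\mathbb R^3$.

Since $n\cdot dN=(\Phi\cdot n)\,dH$, the vector $\kappa$ is horizontal. The definition of $\tau$ then gives $|\kappa|=1$. The $\theta$- and $t$-components of the second identity in (2.1) become
$$\beta=-\tfrac12\alpha,\qquad\beta=\kappa+\tfrac12\alpha .$$
Hence $\alpha=-\kappa$ and
$$\frac{\sigma}{|\tau|^2}\to2\,\overline{(\alpha\cdot\omega)(\beta\cdot\omega)}=\alpha\cdot\beta=-\frac12 .$$
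This holds for both necks, which contradicts $\sigma^+=-\sigma^-$.

Lemma 3.3 now gives $\int_{a+T}^{b-T}M\,dt\lesssim e^{-T}+o(1)$. Together with (3.1), this proves the second statement. ∎

### 3.3 Positive pairs

**Definition 3.5.** Let $q$ be a sequence of frames and write $|\cdot|=|\cdot|_q$. Let $Z,Z^+$ be bounded sequences of vectors with $\langle Z,Z\rangle\to1$ and $\langle Z^+,Z^+\rangle\to1$. Let $R\neq0$ be a sequence of bivectors such that $R=Z\wedge V+o(|R|)$, where $V=\iota_ZR$. We call $(Z,Z^+)$ *positive for $R$ at $q$* if $|R|\to0$ and, for one choice of sign, $D=\pm Z^+-Z$ satisfies
$$\langle D,D\rangle\to0,\qquad\frac{|D|}{|V|}\to\infty,\qquad\frac D{|D|}-\frac V{|V|}\to0 .$$

Here $|V|\approx|R|$, and the first condition determines the sign. Positivity is preserved if we change the sign of $Z$, move $q$ by a bounded distance, or change $Z$ and $Z^+$ by $O(|R|)$.

**Lemma 3.6.**

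a) *Let $(Z,Z^+)$ be positive for each of $R_1,\dots,R_j$, and let $R=\sum R_i+o(\sum|R_i|)$. Then $|R|\approx\sum|R_i|$, and $(Z,Z^+)$ is positive for $R$.*

b) *If $(Z_1,Z_2)$ and $(Z_2,Z_3)$ are positive for $R$, then so is $(Z_1,Z_3)$.*

*Proof.* a) All the vectors $\iota_ZR_i$ have asymptotically the direction $D/|D|$, so they do not cancel.

b) Choose the signs so that the two differences are $D_i=Z_{i+1}-Z_i$. Put $V_i=\iota_{Z_i}R$ and $U=D_1/|D_1|$. From $|D_1|^2\langle U,U\rangle\to0$ we get $\langle Z_1,Z_2\rangle\to1$ and $\langle Z_2,V_1\rangle=\langle D_1,V_1\rangle=o(|V_1|)$. Hence
$$V_2=\iota_{Z_2}(Z_1\wedge V_1)+o(|R|)=V_1+o(|V_1|).$$
So both $D_1$ and $D_2$ have asymptotically the direction $U$, and $|D_i|^2\langle U,U\rangle\to0$. The three conditions for $D_1+D_2$ follow. ∎

### 3.4 Drift along a pair of necks

**Proposition 3.7.** *Let $\Phi^\pm$ be a pair of necks with $M(t)\lesssim|R|_t$ on $[a,b]$. Assume one of the following:*

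*(i) the limits of $e^{-a}\Phi^\pm(a+\cdot,\cdot)$ are the two ends of a catenoid;*

*(ii) $(\bar Y^-(a),\bar Y^+(a))$ is positive for $R$ at the frame $(0,e^a)$.*

*Then $(\bar Y^-(b),\bar Y^+(b))$ is positive for $R$ at $(0,e^b)$. In particular, $|R|_b\to0$.*

*Proof.* **Step 1: a common normal.** In case (i), the two ends are parallel. In case (ii), $M\to0$ near $a$, so the rescaled limits of $Y^\pm$ at $a$ are constant vectors. Their $\xi$-components vanish by (3.1). Their $\mathbb R^3$-components are therefore unit vectors, and these agree up to sign by Definition 3.5.

In both cases we may change the sign of $Y^+$ so that Lemma 3.4 gives the following. For every $\varepsilon>0$ there are $T$ and a unit vector $n_0$ such that
$$|Y^\pm-n_0|_t+M\le\varepsilon\quad\text{for }t\in I=[a+T,b-T].\tag{3.5}$$
We fix $\varepsilon$ small compared with the constants below, which do not depend on $T$ unless indicated.

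**Step 2: alignment.** Put $Z=\bar Y^-$, $D=\bar Y^+-\bar Y^-$, $V=\iota_ZR$ and $V_0=\iota_{n_0}R$. The vector $V_0$ does not depend on $t$. On $I$ we have $M^2\lesssim\varepsilon|R|_t$. So (3.3) and (3.5) give, in the norm $|\cdot|_t$,
$$|V_0|\approx|R|,\qquad V=V_0+O(\varepsilon|R|),\qquad D'=2V_0+O(\varepsilon|R|).\tag{3.6}$$

By (3.3) for the two necks, $R=Z\wedge V+O(M^2)$ and $\bar Y^+\wedge R=O(M^2)$. Thus $\bar Y^+\wedge Z\wedge V=O(|R|^2)$. Since $|Z\wedge V|\approx|R|$, we can write
$$D=cZ+\ell V+O(|R|)$$
with real numbers $c$ and $\ell$. Take the product with $Z$, using $\langle Z,V\rangle=0$ and $2\langle D,Z\rangle=-\langle D,D\rangle+O(M^2)$. This bounds $c$, and we obtain
$$|D-\ell V|\lesssim|R|+|\langle D,D\rangle|.\tag{3.7}$$

**Step 3: growth.** The norms $|\cdot|_t$ of the three components of $V_0$ are constant multiples of $e^t$, $1$ and $e^{-t}$. Split $I$ into at most three consecutive intervals $I_j$, on each of which one component is the largest. Projecting onto that component gives a linear form $\varphi_j$, independent of $t$, with
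$$\varphi_j(V_0)=1,\qquad|\varphi_j(U)|\le\sqrt3\,\frac{|U|_t}{|V_0|_t}\quad\text{for }t\in I_j,\ U\in\mathbb R^{4,1}.$$
Since $|D|_t\le2\varepsilon$, the estimates (3.6) and (3.7) yield, on $I_j$,
$$\varphi_j(D)'\ge1,\qquad\varphi_j(D)=(1+O(\varepsilon))\ell+O(1).\tag{3.8}$$
By the second relation, being bounded below and tending to $+\infty$ both pass from $\varphi_j(D)$ to $\varphi_{j+1}(D)$ at the common endpoint.

At $t=a+T$ we have $\varphi_1(D)\ge-C(T)$. In case (i), this holds because $|R|_a\approx1$. In case (ii), it holds because positivity persists from $a$ to $a+T$, as $\bar Y^\pm$ change only by $O(|R|)$ there. One of the intervals $I_j$ has length tending to infinity. By (3.8), $\ell\to+\infty$ and $|D|/|R|\to\infty$ at $b'=b-T$.

**Step 4: the outer end.** As $D$ is bounded, $|R|_{b'}\to0$. Hence $M\to0$ at bounded distance from $b'$, and the rescaled limits of $Y^\pm$ at $b'$ are constant vectors. By (3.5) with arbitrarily small $\varepsilon$, they have zero $\eta$-components and equal $\mathbb R^3$-components. So the rescaled $D(b')$ tends to a multiple of the null vector $\xi$.

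Whether or not this multiple is zero, $\langle D,D\rangle=o(|D|)$. Now (3.7) reads $D=\ell V+o(|D|)$ with $\ell\to+\infty$. This is positivity at $b'$, and it persists from $b'$ to $b$. ∎

## 4 Proof of Theorem 1.1

Suppose that $\Phi_k$ are Willmore immersions of genus $p$ with diverging conformal classes and $\limsup\mathcal W(\Phi_k)\le8\pi$. By (1.1), Proposition 2.1 applies.

### 4.1 Residues on the double tree

Let $r$ be the root of $\mathcal T$, and let $|\cdot|_v$ be the norm of the frame of $v\in\mathcal T$. Consider $v\ne r$ with parent $u$. By Lemma 3.2, the two edges from $u$ to $v$ are necks $\Phi^\pm$ centered at $y^v$, where $\pm$ labels the copy of $\mathcal T$. We take them over a common interval of length $L_v=\log(s^u/s^v)+O(1)$.

Two circles, one in each neck, together bound a part of $\Sigma$. Hence $\Phi^\pm$ is a pair of necks, and we denote its residue by $R_v$. If $v$ is not a leaf, its first copy is a planar domain bounded by circles in the adjacent necks, so
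$$R_v=\sum_{w\text{ child of }v}R_w.\tag{4.1}$$

In each bubble domain over $v$, fix a connected compact set that contains the adjacent unit pieces of all necks at $v$. Let $M_v$ be the maximum of $|\nabla Y|_v$ on these sets. Since $Y$ is real analytic and not constant, $M_v>0$. The residues of the necks at $v$ are $O(M_v)$ in $|\cdot|_v$.

If the bubbles over $v$ are planes, then $M_v\to0$. By (2.3),
$$M_v\approx|R_v|_v\approx1\ \text{ for a leaf }v,\qquad M_r\approx|R_v|_r\approx1\ \text{ for the child }v\text{ of }r.\tag{4.2}$$

### 4.2 Ascent from the leaves

**Lemma 4.1.** *Let $v\neq r$ have parent $u$.*

a) $M_v\lesssim|R_v|_v+e^{-L_v}M_u$.

b) *If $|R_v|_u\gtrsim M_u$, then the means $(\bar Y^-,\bar Y^+)$ at the outer ends of the necks from $u$ to $v$ are positive for $R_v$ at the frame of $u$.*

*Proof.* We argue by induction, starting from the leaves. Assume both statements for all children of $v$. Call a child $w$ *active* if $|R_w|_v\gtrsim M_v$. After passing to a subsequence, all other children satisfy $|R_w|_v=o(M_v)$.

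**Step 1: no cancellation.** Suppose that some child is active. On each of the two sheets over $v$, the means of $Y$ on the adjacent circles differ by $O(M_v)$. By b) for the active children, the means at the inner ends of the necks from $u$ to $v$ are therefore positive for every active $R_w$. Lemma 3.6 a) and (4.1) give:
$$|R_v|_v\approx M_v,\text{ and these means are positive for }R_v\text{ at the frame of }v.\tag{4.3}$$

**Step 2: proof of a).** For a leaf, a) follows from (4.2). Otherwise, suppose that along a subsequence
$$|R_v|_v+e^{-L_v}M_u=o(M_v).$$
By (4.3), no child is active. For each child $w$, statement a) and (2.4) give
$$e^{-L_w}M_w\lesssim|R_w|_v+e^{-2L_w}M_v=o(M_v).$$
Apply Lemma 3.3 to any neck adjacent to $v$. At a fixed distance $s$ from its end at $v$, we find $\limsup_kM/M_v\le Ce^{-s}$. By (3.2) and (2.4),
$$\limsup_{k\to\infty}\frac{|\nabla Y|_v}{M_v}\le C$$
there, with $C$ independent of $s$.

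Work in the frame of $v$, and choose a base point $z_0$ in each sheet. By (2.2), $|\Delta Y|_v=O(M_v^2)$ on compact sets. So $(Y-Y(z_0))/M_v$ subconverges in $C^1_{\rm loc}$ to a harmonic map $\zeta$ from a punctured sphere to $\mathbb R^{4,1}$.

On each cylindrical end, $\zeta$ has bounded gradient. By (3.3), the mean of $\partial_t\zeta$ over a circle vanishes, because all adjacent residues are $o(M_v)$. Hence the punctures are removable and $\zeta$ is constant. This holds on both sheets, which contradicts the definition of $M_v$.

**Step 3: proof of b).** If $|R_v|_u\gtrsim M_u$, then $|R_v|_v\gtrsim e^{-L_v}M_u$ by (2.4). So a) gives $M_v\lesssim|R_v|_v$. By (3.4), $M(t)\lesssim|R_v|_t$ along the pair of necks.

If $v$ is a leaf, hypothesis (i) of Proposition 3.7 holds. Otherwise, (4.1) shows that some child is active, and (4.3) is hypothesis (ii). In both cases, Proposition 3.7 gives b). ∎

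### 4.3 Conclusion

Let $v$ be the child of the root. By (4.2), Lemma 4.1 b) applies to $v$. It gives $|R_v|_r\to0$, contradicting (4.2).

Hence no sequence of Willmore immersions of genus $p$ with $\limsup\mathcal W\le8\pi$ has diverging conformal classes. By a diagonal argument, there is $\delta_p\in(0,4\pi)$ such that the conformal classes of all Willmore immersions of genus $p$ with $\mathcal W\le8\pi+\delta_p$ lie in a compact set. Theorem 1.1 now follows from (A). ∎

## 5 The torus case

In this section, $\Phi_k$ are Willmore tori with bounded energy and diverging conformal classes.

### 5.1 The bubbles

We call a bubble *umbilic* if it is a branched cover of a plane or of a round sphere.

**Lemma 5.1.** *Every bubble is umbilic, or it is a Möbius image of a non-planar, complete, branched minimal sphere of finite total curvature, called its model. Let $\deg v$ be the degree of the cover or the total multiplicity of the ends of the model.*

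a) *If $m_\infty$ is the total multiplicity of the ends of $\Psi^v$, then $\mathcal W(\Psi^v)=4\pi(\deg v-m_\infty)$. Every point has at most $\deg v$ preimages, counted with multiplicity. Moreover, $4\pi\deg v\le\liminf\mathcal W(\Phi_k)$.*

b) *An end of the model can have nonzero flux only if it is a puncture belonging to an edge of the cycle.*

*Proof.* Let $w=t+i\theta$ be the flat coordinate in which the shortest closed geodesic has length $2\pi$. Bryant's quartic differential $\langle Y_{ww},Y_{ww}\rangle\,dw^4$ is holomorphic and Möbius invariant [2], so it equals $c_k\,dw^4$. The tori become long while their energy stays bounded. Hence some limit on the cylinder is flat, and $c_k\to0$.

Every bubble is obtained by translating $w$ and possibly magnifying the domain, so its quartic differential vanishes. By [2], it is umbilic, or it has a Möbius image that is minimal away from the preimages of $\infty$. These preimages are finite in number. The minimal surface grows polynomially near them and is bounded near the remaining punctures. This gives the model.

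The formula in a) follows from the Gauss–Bonnet theorem and the invariance of $\int|\mathring A|^2d\mu$. Applied to all Möbius images of $\Psi^v$, it bounds the number of preimages. Applied to a compact image, it gives the last inequality by (G1).

Statement b) follows from (2.3), because a small loop around any other point is contractible in the torus. ∎

**Lemma 5.2.**

a) *A model of degree at most two is a catenoid.*

b) *A model of degree at most three whose ends have zero flux is Enneper's surface.*

c) *If two regular points of an umbilic bubble or of Enneper's surface have the same image, their normals are not opposite.*

The proof is given in Appendix B.

### 5.2 Excluding chains of catenoids

**Proposition 5.3.** *After passing to a subsequence and composing with suitable Möbius transformations, there is a bubble which is neither umbilic of degree one nor a Möbius image of a catenoid.*

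*Proof.* Suppose not.

**Step 1: a closed polygon.** By Lemma 5.1 b), the catenoid bubbles lie on the cycle, and the ends of their models are the two punctures of the cycle. There is at least one such bubble, because a vertex of smallest scale on the cycle has two ends. Call them $c_1,\dots,c_J$ in cyclic order, with frames $q_1,\dots,q_J$. Under Möbius transformations these bubbles persist, and their frames transform equivariantly up to bounded distance.

Make $c_{j+1}$ compact, and follow the cycle from $c_{j+1}$ towards $c_j$. The first edge is outgoing, so the next vertex has an end. Suppose this vertex is umbilic. Then it is a plane, and by (G3) a tree is attached below it. All vertices of this tree are planes, and a lowest one has a single edge. This contradicts (G3).

So the next vertex is $c_j$, and the double point of $c_j$ is at infinity. By Lemma 3.2, the part of the torus between $c_j$ and $c_{j+1}$ is a neck. Its frames run along a geodesic segment of $\mathbb H^4$, which joins $q_j$ to $q_{j+1}$ up to bounded distance. We call this segment a *side*. The two sides at $q_j$ both leave asymptotically in the direction of the double point of $c_j$.

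Let $R$ be the residue of the shortest closed geodesic, with conormal in the direction of travel around the cycle. We have $|R|_{q_j}\approx1$ for all $j$. By (3.4),
$$M(t)\lesssim|R|_t\quad\text{on every side}.\tag{5.1}$$
Also, $|R|\lesssim M\to0$ at points of a side whose distance from both endpoints tends to infinity.

**Step 2: a closed walk on a tree.** By Gromov's tree approximation lemma [5, Chapter 2], a finite subset of $\mathbb H^4$ is approximated by a metric tree, with an additive error depending only on its cardinality. Apply this to $q_1,\dots,q_J$, pass to a subsequence, and collapse the edges of bounded length.

We obtain a finite tree whose vertices are sequences of frames and whose edges are geodesic segments of diverging length. Each $q_j$ is at bounded distance from a vertex, and each side stays at bounded distance from a simple path in the tree. Going once around the cycle thus defines a closed walk on the tree.

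At a vertex near some $q_j$ we have $|R|\approx1$, so no side passes through this vertex. By Step 1, the walk always turns back there, and it does so through a catenoid bubble. At any other vertex, the walk never turns back.

Choose Möbius coordinates in which a given edge lies on the vertical axis. Far from the ends of the edge, a side that follows it converges to this axis in the local frames. Therefore each passage through the edge is a neck in these coordinates, after removing bounded pieces and possibly reversing $t$. It still satisfies (5.1).

**Step 3: excursions.** An *excursion from $x$* is a part of the walk that leaves the vertex $x$ along an edge $[x,y]$ and stops at its first return to $x$. We claim that the means of $Y$ at its beginning and at its end are positive for $R$ at $x$.

We use induction on the number of steps. Place $y$ below $x$ on the vertical axis. The first step $\Phi^-$ and the last step $\Phi^+$ form a pair of necks with residue $R$, since they are traversed in opposite directions.

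If $y$ is near some $q_j$, then hypothesis (i) of Proposition 3.7 holds. Otherwise, the walk between these two steps is a nonempty succession of shorter excursions from $y$. The induction hypothesis and Lemma 3.6 b) then give hypothesis (ii). In both cases, Proposition 3.7 proves the claim.

For an excursion from the vertex near $q_1$, the claim gives $|R|_{q_1}\to0$. This is a contradiction. ∎

### 5.3 Proof of Theorem 1.2

Suppose that $\mathcal W(\Phi_k)\le\Lambda<16\pi$. By Lemma 5.1 a), all bubbles have degree at most three.

**Case 1: no bubble of degree three occurs, for any subsequence and any Möbius transformations.** By Lemma 5.2 a), the non-umbilic bubbles are Möbius images of catenoids.

An umbilic bubble of degree two has exactly two points of multiplicity two. The edges at these points lead to bubbles that also have a point of multiplicity two, hence to bubbles of the same kind. So if such bubbles exist, they form a cycle. A vertex of smallest scale on this cycle has two ends of multiplicity two, which is impossible in degree two.

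Thus all umbilic bubbles have degree one. This contradicts Proposition 5.3.

**Case 2: some bubble $P$ has degree three.** Make $P$ compact, so that $\mathcal W(\Psi^P)=12\pi$. By (G1) and Lemma 5.1 a), all other bubbles have zero energy. They are therefore minimal or flat, and their degree is the total multiplicity of their ends.

We count ends as in [21]. Each edge corresponds to one end, and by (G4) the graph has as many edges as vertices. The bubble $P$ has no end, and every other bubble has at least one. Hence one vertex $v_0$ has two ends, and all other vertices except $P$ have exactly one.

Ascend from the two ends of $v_0$. Both paths reach $P$, and we let $u$ be their first common vertex. The two paths from $u$ to $v_0$ form the cycle.

A bubble with a single end has no flux, so by Lemma 5.2 it is flat if its degree is at most two. The edges leaving such a bubble have multiplicity at most that of its end. We deduce:
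$$\text{every edge of multiplicity at most two lies on a directed path to }v_0.\tag{5.2}$$
Indeed, otherwise all vertices below the edge would be flat, and a lowest one would contradict (G3).

In particular, $v_0$ has no branch point of multiplicity two. Let $d$ be the degree of its Gauss map and $\mathfrak b$ its total branching order. By formula (B.1) in Appendix B, $2d+\mathfrak b=\deg v_0$. If $\deg v_0=3$, then $\mathfrak b$ is odd, which forces a branch point of multiplicity two. So $\deg v_0=2$ and $\mathfrak b=0$. Hence $v_0$ is a catenoid, and by (5.2) it has no outgoing edges.

By (G2), the two punctures of $u$ at which the paths start have the same image, namely $\lim(y^{v_0}-y^u)/s^u$. Their multiplicities add up to at most three, so each is at most two. Multiplicities do not increase along the paths. An intermediate vertex would thus be flat, and by (5.2) it would have only two edges, contradicting (G3).

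Hence $u$ is joined to $v_0$ by two edges of multiplicity one. By Lemma 3.2, they form a pair of necks. Let $R$ be its residue.

If $|R|_u\gtrsim1$, then (3.4) and Proposition 3.7 (i) give $|R|_u\to0$, which is absurd. So the residues of $\Psi^u$ at the two punctures vanish. By Lemmas 5.1 b) and 5.2 b), $\Psi^u$ is umbilic or a Möbius image of Enneper's surface. The two punctures have multiplicity one, so they are regular points of it.

The two ends of a catenoid have opposite normals. By Lemma 3.4, the normal is asymptotically constant along each of the two necks. So $\Psi^u$ has opposite normals at two points with the same image. This property is Möbius invariant and contradicts Lemma 5.2 c).

Both cases are impossible, which proves the first statement. Together with (B), it gives the compactness for $\mathcal W\le12\pi$.

For sharpness, we use the complete minimal tori with four embedded planar ends. Costa [4] constructed them on rectangular tori, and Kusner–Schmitt [6, Theorem 27] in every conformal class. Their inversions are smooth Willmore tori with energy $16\pi$, see [2]. ∎

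### 5.4 Proof of Theorem 1.3

By (C), it suffices to show that embedded Willmore tori with bounded energy cannot have diverging conformal classes. Suppose they do, and apply arbitrary Möbius transformations.

By (G3), a cylinder of multiplicity $m\ge2$ contains a closed curve of the form $(e^{im\theta},f(\theta))$ in suitable rescaled coordinates. The function $f(\theta+2\pi/m)-f(\theta)$ has mean zero, so it vanishes somewhere. This would be a self-intersection. Hence all edges have multiplicity one. The umbilic bubbles thus have degree one, and the models are immersed with ends of multiplicity one.

Away from finitely many points, a model is a smooth limit of embedded surfaces. It therefore has no transversal self-intersections. Two minimal discs that meet either coincide locally or cross transversally at nearby points. So the model covers a properly embedded minimal surface of finite total curvature and genus zero.

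By López–Ros [13], this surface is a catenoid. It is covered once, since the ends have multiplicity one. This contradicts Proposition 5.3. ∎

## Appendix A. Proofs of Lemmas 3.2 and 3.3

*Proof of Lemma 3.2.* Let $t$ increase towards $u$, and put $e^\lambda=|\partial_t\Phi|$. After removing bounded pieces, (G3) and $\varepsilon$-regularity give three facts:

- $|\nabla\lambda|\lesssim1$;
- $n$ has small oscillation on each circle;
- $\max_\theta|\nabla n(t,\theta)|^2\lesssim\int_{[t-1,t+1]\times\mathbb S^1}|\nabla n|^2$.

The fields $e_1=e^{-\lambda}\partial_t\Phi$ and $e_2=e^{-\lambda}\partial_\theta\Phi$ satisfy $\partial_t\lambda=\partial_\theta e_1\cdot e_2$. Compare $(e_1,e_2)$ with the orthonormal basis of $n^\perp$ obtained by radial parallel transport on $\mathbb S^2$ from $n(t,0)$. The connection form of this basis is $O(|n-n(t,0)|)$. Integrating over the circle gives
$$\bar\lambda'(t)=j+O\big(\max_\theta|\nabla n|^2\big),\qquad j\in\mathbb Z .$$
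The integer $j$ is constant by continuity, and it equals $1$ by (G3).

Since $\int|\nabla n|^2$ is bounded, $\lambda-t$ has bounded oscillation. After translating $t$, we have $e^\lambda\approx e^t$. At the two ends, $e^\lambda\approx s^v$ and $e^\lambda\approx s^u$, which gives the values of $a$ and $b$.

Integration yields $|\Phi-y^v|\lesssim e^t$. So the flat limits in (G3) are centered at the origin. At the ends, the limits are $\Psi^v$ near its end and $\Psi^u-\Psi^u(z^u)$ near $z^u$. Both avoid the origin after removing a further bounded piece. ∎

*Proof of Lemma 3.3.* We have $\tau=\bar N\wedge\bar N'+O(M^2)$. By (3.1) and (3.2), $|\bar N|=1+O(\varepsilon_0)$ and $|\bar N\cdot\bar N'|\le C\varepsilon_0M$. Hence
$$|\bar N'|\le2|\tau|+C\varepsilon_0M .$$

Put $\tilde N=N-\bar N$ and $y(t)=\|\tilde N(t,\cdot)\|_{L^2(\mathbb S^1)}$. Wirtinger's inequality and (3.2) give $y''\ge y-CM^2$ wherever $y>0$. By the maximum principle,
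$$y(t)\le C\Big(e^{a-t}M_a+e^{t-b}M_b+\int_a^be^{-|t-s|}M(s)^2\,ds\Big).$$
Write $w_\gamma(t)=|\tau|+e^{\gamma(a-t)}M_a+e^{\gamma(t-b)}M_b$. We apply the interior gradient estimate to $\tilde N$ and absorb the term $C\varepsilon_0M$. This gives
$$M(t)\le C\Big(w_1(t)+\int_a^be^{-|t-s|}M(s)^2\,ds+\sup_{|s-t|\le1}M(s)^2\Big),\tag{A.1}$$
with an absolute constant $C$. Within distance one of the endpoints, (A.1) is trivial.

Let $K=\sup M/(w_{3/4}+\delta)$ for some $\delta>0$. Inserting $M^2\le\varepsilon_0K(w_{3/4}+\delta)$ into (A.1) gives $K\le C+C\varepsilon_0K$. For small $\varepsilon_0$, letting $\delta\to0$ shows that $M\le Cw_{3/4}$. Therefore $M^2\le Cw_{3/2}$, and a second application of (A.1) yields $M\le Cw_1$. ∎

## Appendix B. Minimal spheres of small degree

Consider a complete branched minimal sphere of finite total curvature, possibly planar. Suppose it has $j$ ends of total multiplicity $m$, total branching order $\mathfrak b$, and Gauss map of degree $d$. The Gauss–Bonnet theorem gives
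$$2d+\mathfrak b=m+j-2.\tag{B.1}$$
By Osserman [17], the only examples with $d=1$ and $\mathfrak b=0$ are the catenoid and Enneper's surface.

*Proof of Lemma 5.2.* A model has $d\ge1$.

a) If $m\le2$, then (B.1) forces $m=j=2$, $d=1$ and $\mathfrak b=0$.

b) By the Weierstrass representation, the Gauss map is ramified at an end of multiplicity one with zero flux. In total, it has at most $2d-2$ ramification points.

If $j=3$, then $d\le2$, but there are three such ends. If $j=2$, then $d=1$, but there is at least one such end. So $j=1$, and (B.1) gives $m=3$, $d=1$ and $\mathfrak b=0$.

c) An umbilic bubble is a holomorphic map to an oriented plane or sphere. Its normals therefore agree at points with the same image.

Enneper's surface is $z\mapsto(z-\bar z^3/3,\operatorname{Re}z^2)\in\mathbb C\times\mathbb R$. Two points with opposite normals have the form $\rho e^{i\phi}$ and $-\rho^{-1}e^{i\phi}$. Their first components agree only if
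$$3e^{4i\phi}=\rho^2-1+\rho^{-2}.$$
This forces $e^{4i\phi}=1$ and $\rho\ne1$. But then their last components $\rho^{\pm2}\cos2\phi$ are different. ∎
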